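\documentclass[a4paper,11pt]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hd}{\mathcal{H}^{d-1}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Dv}{Div}
\DeclareMathOperator{\supp}{supp}

\title{A max-flow min-cut theorem in Sobolev spaces and the Bourgain--Brezis problem off the critical exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{small}
\noindent\textbf{Abstract.}
We show that a pointwise bound and Sobolev regularity can be imposed simultaneously on a solution of $\dv u=f$ in $\R^d$.
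Let $1<p<\infty$, $f\in L^p$ and $w\ge0$ with $\nabla w\in L^p$.
If the equation has a measurable solution of modulus at most $w$, then it has a solution with $|u|\le Cw$ and $\|\nabla u\|_p\le C(\|f\|_p+\|\nabla w\|_p)$, where $C$ depends only on $d$ and $p$.
The case of $p=d$ and constant $w$ is the theorem of Bourgain and Brezis.
Our result determines the divergences of bounded Sobolev fields for every $p$, and it holds in Lorentz spaces as well.
For $p\le d$ it gives Sobolev solutions that are dominated by the fractional maximal function of $f$.
The proof reconstructs a Sobolev field from a rough flux and shows that the residual is small both in norm and across every cut.
\end{small}

\medskip
\noindent\textbf{Key words.} divergence equation, Bourgain--Brezis theorem, max-flow min-cut, flux reconstruction.

\medskip
\noindent\textbf{AMS subject classifications.} 35F05, 46E35, 42B25, 49Q20.

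\section{Introduction}

We study the equation
\begin{equation}\label{eq:div}
\dv u=f\qquad\text{in }\R^d,\quad d\ge2,
\end{equation}
and ask whether one solution can be both small and regular.
Each requirement is well understood on its own.
If $f\in L^p$ with $1<p<\infty$, Calder\'on--Zygmund theory gives a solution with $\nabla u\in L^p$.
If a capacity $w\ge0$ is prescribed, the continuous max-flow min-cut theorem (see \cite{Str}) gives a solution with $|u|\le w$ exactly when
\begin{equation}\label{eq:cut}
\Big|\int_Af\Big|\le\int_{\partial A}w\,d\Hd\qquad\text{for all bounded smooth open sets }A.
\end{equation}
The first solution ignores $w$, and the second is merely measurable.
Bourgain and Brezis \cite{BB03} discovered that the two requirements are compatible in one critical case: for $f\in L^d$ there is a bounded solution with $\nabla u\in L^d$.
They also showed that it cannot be selected by a bounded linear operator.

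Their theorem has been extended to Hodge systems \cite{BB07} and to fractional spaces \cite{BMR,BRWY}, and the Hilbertian case has short Fourier proofs \cite{Maz,Mir}.
We refer to \cite{VS} for a survey and to \cite{Ars} for recent work.
All these results concern spaces with critical scaling, where the norm of $f$ controls the size of the solution.
A second line of work characterizes or constructs bounded and continuous solutions without controlling their gradient \cite{DP,PT,Tad}.
On arbitrary domains, solutions in weighted Lebesgue spaces and in weighted Sobolev spaces are constructed in \cite{DMRT}.
To our knowledge it has remained open, for every $p<d$, which functions are divergences of bounded fields with gradient in $L^p$.
We know of no result that combines a general capacity with the full regularity.

We prove that \eqref{eq:cut} is the only obstruction.
For all $d\ge2$ and $1<p<\infty$, and whenever $f$ and $\nabla w$ belong to $L^p$, condition \eqref{eq:cut} implies that \eqref{eq:div} has a solution with
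\[
|u|\le Cw,\qquad\|\nabla u\|_p\le C\big(\|f\|_p+\|\nabla w\|_p\big)
\]
(Theorem \ref{thm:main}).
The capacity may be unbounded and may vanish on sets of any shape.

Two ideas in the proof are due to Bourgain and Brezis \cite{BB03,BB07}.
One is to truncate each component of a field separately, with cut-offs elongated in the direction of that component.
The other is to remove a small residual by iteration.
In the critical case, a residual that is small in $L^d$ automatically satisfies \eqref{eq:cut} with a small constant, by the isoperimetric inequality.
This fails in general, and it is the main difficulty.
We therefore blend the Calder\'on--Zygmund solution with the rough flux, scale by scale and without changing the divergence (Section \ref{sec:dec}).
After truncation, the resulting field follows the rough flux closely enough for the residual to be small across every cut (Section \ref{sec:res}).

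\section{Problem formulation and notation}

Let $X$ be the Lorentz space $L^{p,q}(\R^d)$ with $1<p<\infty$ and $1\le q\le\infty$, equipped with a Banach function norm.
The choice $q=p$ gives $X=L^p$.
We fix $\sigma:=(1+p)/2$ and $\alpha:=1-1/\sigma\in(0,1)$.
We write $a\lesssim b$ if $a\le Cb$ with $C$ depending only on $d,p,q$, and $a\approx b$ if also $b\lesssim a$.
Hidden constants never depend on the parameters $N,\eps,\eta$ introduced below.

\subsection{Admissible data}

\begin{definition}[Admissible pair and flux]
Let $f\in X$ and $0\le w\in W^{1,1}_\loc(\R^d)$ with $\nabla w\in X$.
The pair $(f,w)$ is \emph{admissible} if \eqref{eq:cut} holds, with $w$ understood as a trace.
A \emph{flux} for $(f,w)$ is a measurable field $j$ with $\dv j=f$ and $|j|\le w$.
\end{definition}

\begin{lemma}[Existence of a flux]\label{lem:flux}
The pair $(f,w)$ is admissible if and only if it has a flux.
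\end{lemma}
\begin{proof}
By Sard's theorem and the coarea formula, \eqref{eq:cut} implies $|\int f\varphi|\le\int w|\nabla\varphi|$ for all $\varphi\in C_c^\infty$.
The Hahn--Banach theorem in $L^1(w\,dx;\R^d)$ then gives a flux.
For the converse, test $\dv j=f$ with $(1-\operatorname{dist}(\cdot,A)/t)_+$ and let $t\to0$.
\end{proof}

Until the end of Section \ref{sec:res} we fix an admissible pair with flux $j$.
We assume that $f\ne0$ and that $w$ is smooth and strictly positive.
No estimate depends quantitatively on these assumptions.

\subsection{The control weight}

Let $\mathcal Rf:=\nabla^2\Delta^{-1}f$ be the matrix of second order Riesz transforms of $f$.
The following weight is obtained by the iteration of Rubio de Francia \cite{RdF}.

\begin{lemma}[Control weight]\label{lem:weight}
There is a function $g\ge|f|+|\nabla w|+|\mathcal Rf|$ with $\|g\|_X\lesssim\|f\|_X+\|\nabla w\|_X$ such that
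\begin{equation}\label{eq:A1}
\Big(\fint_Rg^\sigma\Big)^{1/\sigma}\lesssim g(x)\qquad\text{for all axis-parallel boxes $R$ and all }x\in R.
\end{equation}
\end{lemma}
\begin{proof}
Put $M_\sigma h(x):=\sup_{R\ni x}(\fint_R|h|^\sigma)^{1/\sigma}$.
The strong maximal operator is bounded on $L^r$ for all $r>1$ \cite{JMZ}.
Hence the sublinear operator $M_\sigma$ is bounded on $L^r$ for $r>\sigma$, and by interpolation on $X$.
Call its norm $K$.
The operator $\mathcal R$ is also bounded on $X$.
With $h:=|f|+|\nabla w|+|\mathcal Rf|$, the function $g:=\sum_{n\ge0}(2K)^{-n}M_\sigma^nh$ satisfies $\|g\|_X\le2\|h\|_X$ and $M_\sigma g\le2Kg$.
\end{proof}

\textbf{Local averages.}
Fix a radial mollifier $0\le\rho\in C_c^\infty(B(0,1))$ with $\rho(0)>0$ and $\int\rho=1$, and let $\rho_i:=2^{-id}\rho(2^{-i}\cdot)$ for $i\in\Z$.
If $h$ is one of $j,w,g,\mathcal Rf$, we write $h_i:=h*\rho_i$.
We set
\[
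\gamma_i:=2^ig_i>0.
\]
Since $g\in X$, we have $g_i\to0$ uniformly as $i\to\infty$.
By \eqref{eq:A1}, the average of $g$ over a ball is comparable to its infimum there.
Hence, for $m\le i$ and $|x-y|\le50\cdot2^i$,
\begin{equation}\label{eq:g}
g_i(x)\lesssim g(y),\qquad g_i(x)\lesssim g_m(y)\lesssim2^{d(i-m)}g_i(x).
\end{equation}
The Poincar\'e inequality and telescoping give, for $m\le i$,
\begin{equation}\label{eq:w}
\fint_{B(x,100\cdot2^i)}|w-w_i(x)|\lesssim\gamma_i(x),\qquad
|w_m-w_i|\lesssim\sum_{l=m}^i\gamma_l\lesssim2^ig_m.
\end{equation}
Moreover,
\begin{equation}\label{eq:der}
|\nabla^k\gamma_i|+|\nabla^kw_i|\lesssim2^{-ik}\gamma_i\qquad(k=1,2).
\end{equation}

\section{Multi-scale decomposition}\label{sec:dec}

We first build a regular solution from pieces, each of which lives where $w$ is nearly constant on the scale of the piece.

\textbf{Local potentials.}
By Newton's theorem the field $\kappa_i:=\nabla\Delta^{-1}(\rho_i-\rho_{i+1})$ is smooth and supported in $B(0,2^{i+1})$.
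It satisfies $\kappa_i=2^{i(1-d)}\kappa_0(2^{-i}\cdot)$.
Define a vector field $V_i$ and an antisymmetric matrix field $\Psi_i$ by
\[
V_i:=\kappa_i*f,\qquad\Psi_i^{ab}:=\kappa_i^b*j^a-\kappa_i^a*j^b.
\]
With $\Dv$ denoting the row-wise divergence, we have
\begin{equation}\label{eq:pot}
\Dv\Psi_i=j_i-j_{i+1}-V_i,\qquad\nabla V_i=(\mathcal Rf)_i-(\mathcal Rf)_{i+1}.
\end{equation}
Recall that $\dv\Dv\Psi=0$ for every antisymmetric $\Psi$.

\textbf{Blending.}
Let $H:\R\to[0,1]$ be smooth, with $H=1$ on $(-\infty,1]$ and $H=0$ on $[2,\infty)$.
For a parameter $N$, assumed larger than a constant depending on $d,p,q$, put
\[
b_i:=H(N\gamma_i/w_i),\qquad Z_i:=b_iV_i+(b_{i-1}-b_i)j_i-\Psi_i\nabla b_i.
\]
By \eqref{eq:pot}, $Z_i=b_{i-1}j_i-b_ij_{i+1}-\Dv(b_i\Psi_i)$.
Therefore
\begin{equation}\label{eq:tel}
\sum_{i=m}^kZ_i=b_{m-1}j_m-b_kj_{k+1}-\Dv\sum_{i=m}^kb_i\Psi_i.
\end{equation}
We call $i$ \emph{active} at $x$ if $x\in\supp Z_i$.

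\begin{lemma}[Local bounds]\label{lem:loc}
There is a constant $C_1\lesssim1$ such that the following hold.
\begin{enumerate}
\item[(a)] If $i$ is active at $x$, then $N\gamma_i(x)\lesssim w_i(x)$.
\item[(b)] If $w_i(x)\ge C_1N\gamma_i(x)$, then $Z_i=V_i$ near $x$.
\item[(c)] Everywhere, $|Z_i|+2^i|\nabla Z_i|\lesssim N\gamma_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\gamma_{i-1}\approx\gamma_i$ and $|w_{i-1}-w_i|\lesssim\gamma_i$.
So $b_{i-1}=b_i=0$ near $x$ if $N\gamma_i(x)/w_i(x)$ exceeds a large constant, and $b_{i-1}=b_i=1$ near $x$ if this ratio is below a small constant.
This proves (a) and (b).

For (c), note that $|V_i|+2^i|\nabla V_i|\lesssim\gamma_i$.
By (b) we may thus assume $w_i(x)\le C_1N\gamma_i(x)$.
From \eqref{eq:der} we get $|\nabla^kb_i|\lesssim2^{-ik}$ for $k=1,2$.
From $|j|\le w$ and \eqref{eq:w} we get
\[
|j_i|+2^i|\nabla j_i|+2^{-i}|\Psi_i|+|\nabla\Psi_i|\lesssim w_i+\gamma_i.
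\]
At $x$ the right hand side is $\lesssim N\gamma_i$, and (c) follows.
\end{proof}

\begin{lemma}[Summation over active scales]\label{lem:sum}
Let $x\in\R^d$ and $\tau>0$.
Let $I$ be the set of indices that are active at $x$ and satisfy $2^{-i}w_i(x)\le\tau$.
Then $\sum_{i\in I}Ng_i(x)\lesssim\tau$.
\end{lemma}
\begin{proof}
For $\mu\in2^\Z$ let $I_\mu:=\{i\in I:\mu\le g_i(x)<2\mu\}$.
If $m\le i$ both belong to $I_\mu$, then at $x$
\[
|w_m-w_i|\lesssim2^ig_m\lesssim\gamma_i\lesssim w_i/N,
\]
so that $w_i\le2w_m$.
By Lemma \ref{lem:loc}(a), it follows that $N\mu\lesssim2^{-i}w_i\lesssim2^{m-i}\tau$.
Hence $I_\mu$ is empty unless $N\mu\lesssim\tau$, and $\#I_\mu\lesssim1+\log_+(\tau/(N\mu))$.
Summing $N\mu\,\#I_\mu$ over $\mu$ gives the claim.
\end{proof}

\begin{lemma}[Partial sums]\label{lem:part}
The fields $J_{m,k}:=\sum_{i=m}^kZ_i$ satisfy $|\nabla J_{m,k}|\lesssim Ng$.
As $m\to-\infty$ and $k\to\infty$, we have, in the sense of distributions,
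\[
b_{m-1}j_m\to j,\qquad\dv J_{m,k}\to f.
\]
\end{lemma}
\begin{proof}
Fix $x$ with $g(x)<\infty$ and a large constant $C_2$.
By Lemmas \ref{lem:loc}(c) and \ref{lem:sum}, the indices with $2^{-i}w_i(x)\le C_2Ng(x)$ satisfy $\sum|\nabla Z_i(x)|\lesssim C_2Ng(x)$.
Let $i_0$ be the largest index in $[m,k]$ that violates this inequality, if there is one.
For $l\le i_0$ we have $|w_l-w_{i_0}|\lesssim2^{i_0}g$ at $x$.
For suitable $C_2\lesssim1$ this gives $w_l\ge w_{i_0}/2\ge C_1N\gamma_l$, so $Z_l=V_l$ near $x$.
By \eqref{eq:pot} and \eqref{eq:g},
\[
\Big|\sum_{l=m}^{i_0}\nabla Z_l(x)\Big|=|(\mathcal Rf)_m(x)-(\mathcal Rf)_{i_0+1}(x)|\lesssim g(x).
\]
This proves the gradient bound.

As $m\to-\infty$, we have $\gamma_m\lesssim2^mg\to0$ almost everywhere and $w_m\to w>0$.
Thus $b_{m-1}j_m\to j$ in $L^1_\loc$.
As $k\to\infty$,
\[
|\nabla(b_kj_{k+1})|\lesssim2^{-k}(w_k+\gamma_k)\lesssim2^{-k}w_0+\sum_{l=0}^k2^{l-k}g_l\to0
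\]
locally uniformly.
It remains to take the divergence in \eqref{eq:tel}.
\end{proof}

\section{Reconstruction and residual analysis}\label{sec:res}

The sum of the $Z_i$ need not be dominated by $w$, because many scales can contribute at one point.
We truncate it and then estimate the resulting residual, first pointwise and then across cuts.

\subsection{The reconstruction}

The cut-offs are built from the following functions.
The gain in the direction $a$ rests on $\sigma>1$, and hence on $p>1$.

\begin{lemma}[Anisotropic majorants]\label{lem:T}
For $a\in\{1,\dots,d\}$, $\lambda>0$ and $0<t<1$ there is a function $0\le T=T^a_{\lambda,t}\in W^{1,1}_\loc$ with the following properties.
\begin{enumerate}
\item[(a)] $\sum_{m:\,g_m(x)\ge\lambda}\gamma_m(x)\le4T(x)$ for all $x$.
\item[(b)] If $T(x)>0$, then $\lambda\lesssim t^{-1/\sigma}g(x)$.
\item[(c)] $|\nabla T|\lesssim t^{-1/\sigma}g$ and $|\partial_aT|\lesssim t^\alpha g$ almost everywhere.
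\end{enumerate}
\end{lemma}
\begin{proof}
Let $|z|_t:=\max\{t|z_a|,\max_{b\ne a}|z_b|\}$.
For $\mu\in\{\lambda,2\lambda,4\lambda,\dots\}$ put
\[
D_\mu(x):=\sup\big\{(2^m-|x-y|_t)_+:\ m\in\Z,\ y\in\R^d,\ g_m(y)\ge\mu\big\},
\]
with $\sup\emptyset=0$, and let $T:=\sum_\mu\mu D_\mu$.
The $D_\mu$ are uniformly bounded, since $g_m\to0$ uniformly as $m\to\infty$.
They are $1$-Lipschitz with respect to $|\cdot|_t$.

If $\mu\le g_m(x)<2\mu$, then $2^m\le D_\mu(x)$.
These indices therefore contribute at most $4\mu D_\mu(x)$ to the sum in (a), which proves (a).

If $D_\mu(x)>0$, there are $m,y$ with $g_m(y)\ge\mu$ such that the box $R=\{z:|z-y|_t\le2^m\}$ contains $x$.
This box contains $B(y,2^m)$ and has volume $2^{d(m+1)}/t$.
By H\"older's inequality and \eqref{eq:A1},
\[
\mu\le g_m(y)\lesssim t^{-1/\sigma}\Big(\fint_Rg^\sigma\Big)^{1/\sigma}\lesssim t^{-1/\sigma}g(x).
\]
This proves (b).
It also shows that $\sum_\mu\mu\mathbf1_{\{D_\mu>0\}}\lesssim t^{-1/\sigma}g$.
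Since $|\nabla D_\mu|\lesssim\mathbf1_{\{D_\mu>0\}}$ and $|\partial_aD_\mu|\le t\,\mathbf1_{\{D_\mu>0\}}$ almost everywhere, the series converges in $W^{1,1}_\loc$ and (c) follows.
\end{proof}

\textbf{Choice of parameters.}
For small $\eps>0$ we set
\begin{gather*}
N:=\eps^{-3d},\qquad\Lambda:=\log(1/\eps),\qquad\delta:=\Lambda\eps^{\alpha/2},\\
(t_1,S_1):=(\eps,\eps^{-\alpha/2}),\qquad(t_2,S_2):=\big((\eps/N)^{1/\alpha},N\big).
\end{gather*}
Thus $t_\nu\le\eps$ and $S_\nu t_\nu^\alpha\le\eps^{\alpha/2}$ for $\nu=1,2$, and $\delta\to0$ as $\eps\to0$.

Choose a smooth $\psi\ge0$ supported in $[\frac12,2]$ with $\sum_{n\in\Z}\psi(2^{-n}s)=1$ for $s>0$.
Put $Z_{i,n}:=\psi(2^{-n}w_i)Z_i$.
On its support $w_i\approx2^n$.
By \eqref{eq:der} and Lemma \ref{lem:loc}(a), $Z_{i,n}$ also obeys the bound of Lemma \ref{lem:loc}(c).
For given $i$ and $x$, at most three of these supports contain $x$.

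\begin{definition}[Reconstructed field]
With $\lambda_\nu:=t_\nu^{-2}2^{n-i}$, let
\[
\chi^a_{i,n}:=\min\Big\{1,\ 2^{-n}\sum_{\nu=1}^2S_\nu T^a_{\lambda_\nu,t_\nu}\Big\}.
\]
We define the fields $e_i$ and $U$ by
\[
e_i^a:=\sum_n\chi^a_{i,n}Z^a_{i,n},\qquad U:=\sum_{i\in\Z}(Z_i-e_i).
\]
We call $(i,n)$ \emph{retained} at $x$ if $x\in\supp Z_{i,n}$ and $\chi^a_{i,n}(x)<1$ for some $a$.
\end{definition}

The term $\nu=1$ discards a piece wherever $w$ has drifted away from its amplitude $2^n$.
The term $\nu=2$ limits the total size of the remaining pieces.

\begin{lemma}[Retained pieces]\label{lem:ret}
Let $\eps$ be small and let $(i,n)$ be retained at $x$.
Then, at $x$,
\[
\sum_{m\le i}\gamma_m\lesssim\eps^{\alpha/2}2^n,\qquad w\approx w_m\approx2^n\ \ (m\le i),\qquad\sum_{m\le i}|Z_m|\lesssim\Lambda w.
\]
\end{lemma}
\begin{proof}
By Lemma \ref{lem:T}(a) and $\chi^a_{i,n}(x)<1$,
\begin{equation}\label{eq:high}
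\sum_{m:\,g_m\ge\lambda_\nu}\gamma_m\le4\cdot2^n/S_\nu\qquad(\nu=1,2).
\end{equation}
For $m\le i$ with $g_m<\lambda_1$, we use \eqref{eq:g} and Lemma \ref{lem:loc}(a) to obtain
\[
\gamma_m\lesssim2^n\min\big\{\eps^{-2}2^{m-i},\ N^{-1}2^{(d-1)(i-m)}\big\}.
\]
Use the first bound if $2^{i-m}>\eps^{-3}$ and the second otherwise.
The sum of these terms is then $\lesssim(\eps+\eps^3)2^n$.
Together with \eqref{eq:high} for $\nu=1$, this gives the first claim.
The second follows from \eqref{eq:w} and $w_m(x)\to w(x)$ as $m\to-\infty$.

By Lemma \ref{lem:loc}, $|Z_m|\lesssim\min\{N\gamma_m,w_m\}$.
By \eqref{eq:high} for $\nu=2$, the indices with $g_m\ge\lambda_2$ contribute $\lesssim2^n$ to the last sum.
The others contribute
\[
\lesssim2^n\sum_{m\le i}\min\{Nt_2^{-2}2^{m-i},1\}\lesssim2^n\log(Nt_2^{-2})\lesssim\Lambda2^n.\qedhere
\]
\end{proof}

\begin{theorem}[Pointwise estimates]\label{thm:pw}
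For small $\eps$, the field $U$ belongs to $W^{1,1}_\loc$.
Almost everywhere it satisfies
\[
|U|\lesssim\Lambda w,\qquad|\nabla U|\le C_\eps g,\qquad|f-\dv U|\lesssim\delta g,\qquad\sum_i2^{-i}|e_i|\lesssim\eps g,
\]
where $C_\eps$ depends only on $\eps,d,p,q$.
\end{theorem}
\begin{proof}
Apply the last estimate of Lemma \ref{lem:ret} to the largest $i$ in any finite family of retained pairs.
This shows that
\begin{equation}\label{eq:kept}
\sum_{(i,n)\text{ retained at }x}|Z_{i,n}(x)|\lesssim\Lambda w(x).
\end{equation}
Hence the series for $U$ converges absolutely and in $L^1_\loc$, and $|U|\lesssim\Lambda w$.

Suppose that $x\in\supp Z_{i,n}$ and $\chi^a_{i,n}(x)>0$.
By Lemma \ref{lem:T}(b), we have $t_\nu^{-2}2^{n-i}\lesssim t_\nu^{-1}g(x)$ for some $\nu$.
Hence $2^{-i}w_i(x)\lesssim\eps g(x)$, and Lemma \ref{lem:sum} yields
\begin{equation}\label{eq:killed}
\sum_{i,n}\chi^a_{i,n}\big(|\nabla Z_{i,n}|+2^{-i}|Z_{i,n}|\big)\lesssim\eps g.
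\end{equation}
This contains the last claim.

Next, $\nabla\chi^a_{i,n}=0$ almost everywhere on $\{\chi^a_{i,n}=1\}$.
Where $(i,n)$ is retained we have $2^n\approx w$.
So Lemma \ref{lem:T}(c) and \eqref{eq:kept} give
\[
\sum_{i,n}|Z_{i,n}|\,|\partial_a\chi^a_{i,n}|\lesssim\Lambda\eps^{\alpha/2}g,\qquad
\sum_{i,n}|Z_{i,n}|\,|\nabla\chi^a_{i,n}|\lesssim\Lambda\sum_\nu S_\nu t_\nu^{-1/\sigma}g.
\]
Only $\partial_a\chi^a_{i,n}$ enters the divergence.
With \eqref{eq:killed} we obtain $\sum_i|\dv e_i|\lesssim\delta g$ and $\sum_i|\nabla e_i|\le C_\eps g$.
Now pass to the limit in $J_{m,k}-\sum_{i=m}^ke_i$ using Lemma \ref{lem:part}.
This gives the gradient bound, with a larger $C_\eps$, and $f-\dv U=\sum_i\dv e_i$.
\end{proof}

\subsection{The residual across cuts}

Let $\eta>0$ be a small constant depending only on $d,p,q$; it is fixed in Lemma \ref{lem:dens}.
From now on $\eps$ is small in terms of $\eta$.
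We write $\tilde f:=f-\dv U$ and may assume $|\tilde f|\le g$.

A ball $B(x,2^k)$ is called \emph{critical} if $k$ is the smallest integer with $\gamma_k(x)\ge\eta w_k(x)$.
Comparison with the index $k-1$, using \eqref{eq:g} and \eqref{eq:w}, shows that then $\gamma_k(x)\approx\eta w_k(x)$.

\begin{lemma}[Weak consistency on critical balls]\label{lem:cons}
Let $B(x,r)$ with $r=2^k$ be critical, and let $W:=w_k(x)$.
On $B(x,20r)$ we have
\[
j-U=\Dv\Psi+E\qquad\text{with}\qquad\fint_{B(x,20r)}\big(r^{-1}|\Psi|+|E|\big)\lesssim\eps W.
\]
\end{lemma}
\begin{proof}
Let $y\in B(x,20r)$.
By \eqref{eq:g} and \eqref{eq:w}, $w_k(y)\approx W$ and $\gamma_k(y)\approx\eta W$.
If a pair $(i,n)$ with $i\ge k$ were retained at $y$, Lemma \ref{lem:ret} would give $\gamma_k(y)\lesssim\eps^{\alpha/2}w_k(y)$.
This is impossible for small $\eps$.
Hence $U=\sum_{i\le k}(Z_i-e_i)$ on $B(x,20r)$.

If $\eps r\le2^i\le r$, then $w_i(y)\lesssim\eps^{-d}W$ and $\gamma_i(y)\gtrsim\eps\eta W$.
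So $N\gamma_i(y)/w_i(y)\gtrsim\eta\eps^{1-2d}$, and $b_i(y)=0$ for small $\eps$.
By \eqref{eq:tel} and Lemma \ref{lem:part}, the asserted identity holds with
\[
\Psi:=\sum_{2^i<\eps r}b_i\Psi_i,\qquad E:=\sum_{i\le k}e_i.
\]
The average of $|\Psi_i|$ over $B(x,20r)$ is $\lesssim2^iW$.
By Theorem \ref{thm:pw}, $|E|\lesssim\eps rg$, and the average of $rg$ is $\lesssim\eta W$.
\end{proof}

\textbf{Extremal cuts.}
We use standard facts on sets of finite perimeter (see \cite{Mag}).
Such a set $A$ is identified with its set of density points, and $\partial^*A$ is its reduced boundary.
Put $P_w(A;O):=\int_{O\cap\partial^*A}w\,d\Hd$ and $P_w(A):=P_w(A;\R^d)$.
Fix a closed ball $\mathcal B$ and a sign.
Since $w$ is continuous and positive, the functional
\begin{equation}\label{eq:F}
F(A):=\pm\int_A\tilde f-\tfrac12P_w(A)
\end{equation}
has a maximizer among the subsets of $\mathcal B$ of finite perimeter.

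\begin{lemma}[Density of extremal cuts]\label{lem:dens}
For a sufficiently small $\eta$ the following holds for every maximizer $A$ of \eqref{eq:F}.
At $\Hd$-almost every $x\in\partial^*A$ there is a critical ball $B(x,r)$, $r=2^k$.
With $W=w_k(x)$ it satisfies $|A\cap B(x,r)|\ge\eta|B(x,r)|$ and
\[
\eta Wr^{d-1}\lesssim P_w(A;B(x,r))\le P_w(A;B(x,11r))\lesssim Wr^{d-1}.
\]
\end{lemma}
\begin{proof}
Since $g\in L^1_\loc$, we have $\gamma_i(x)\to0$ as $i\to-\infty$ for $\Hd$-almost every $x$ \cite[Section 2.4.3]{EG}.
Fix such an $x\in\partial^*A$ and write $B_s:=B(x,s)$.
Let $k\in\Z\cup\{\infty\}$ be the smallest index with $\gamma_k(x)\ge\eta w_k(x)$.
Then $\gamma_i(x)\lesssim\eta w_i(x)$ for all integers $i\le k$.

Comparing $A$ with $A\setminus B_t$ gives, for almost every $t$,
\begin{equation}\label{eq:comp}
P_w(A;B_t)\le\int_{A\cap\partial B_t}w\,d\Hd+2\int_{B_t}g.
\end{equation}
If $B_t\subset\mathcal B$, comparison with $A\cup B_t$ gives the same bound with $\partial B_t\setminus A$ in place of $A\cap\partial B_t$.

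Let $\vartheta(s):=|A\cap B_s|/|B_s|$.
For $i\le k$ and $2^{i-2}\le s\le2^i$, apply the Sobolev--Poincar\'e inequality in $BV(B_s)$ to $w\mathbf1_A$ and to $w$.
With \eqref{eq:w} this gives
\begin{equation}\label{eq:iso}
\min\{\vartheta(s),1-\vartheta(s)\}^{\frac{d-1}d}\,w_i(x)s^{d-1}\lesssim P_w(A;B_s)+\eta\,w_i(x)s^{d-1}.
\end{equation}

We claim that $\eta<\vartheta(s)<1-\eta$ for all $s\le2^k$.
The function $\vartheta$ is continuous and tends to $\frac12$ as $s\to0$.
If the claim fails, let $s$ be the first radius at which it does, and let $2^{i-1}<s\le2^i$.
Suppose that $\vartheta(s)=\eta$.
Then $\int_{A\cap B_s}w\lesssim\eta w_i(x)s^d$ by \eqref{eq:w}.
A suitable $t\in(s/2,3s/4)$ in \eqref{eq:comp} therefore gives
\[
P_w(A;B_{s/2})\lesssim\eta\,w_i(x)s^{d-1}.
\]
If instead $\vartheta(s)=1-\eta$, the convexity of $\mathcal B$ forces $B_{3s/4}\subset\mathcal B$ for small $\eta$.
The second comparison then gives the same bound.
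In both cases \eqref{eq:iso} at the radius $s/2$ yields $\eta^{(d-1)/d}\lesssim\eta$.
This is false for small $\eta$, which proves the claim.

Since $A$ is bounded, the claim implies $k<\infty$.
The lower bound for the perimeter follows from \eqref{eq:iso} with $s=r$.
The upper bound follows from \eqref{eq:comp} with a suitable $t\in(11r,20r)$, by \eqref{eq:g} and \eqref{eq:w}.
\end{proof}

\begin{theorem}[Cut estimate for the residual]\label{thm:cut}
If $\eps$ is small enough in terms of $d,p,q$, then $(\tilde f,w/2)$ is admissible.
\end{theorem}
\begin{proof}
Suppose not.
Then, for some ball $\mathcal B$ and some sign, a maximizer $A$ of \eqref{eq:F} has $F(A)>0$.

\emph{Localization.}
The critical balls of Lemma \ref{lem:dens} have bounded radii.
By Vitali's lemma there are disjoint ones $B_l=B(x_l,r_l)$, with values $W_l$, such that the balls $5B_l$ cover $\Hd$-almost all of $\partial^*A$.
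Only finitely many have any given radius, so we may order them by non-increasing radius.
Take standard cut-offs $\xi_l\in C_c^\infty(10B_l;[0,1])$ with $\xi_l=1$ on $5B_l$, and put
\[
\zeta_l:=\xi_l\prod_{m<l}(1-\xi_m),\qquad\Theta_n:=\sum_{l\le n}\zeta_l=1-\prod_{l\le n}(1-\xi_l).
\]
The radii are powers of two, and the balls $10B_m$ of any one radius have bounded overlap.
Summing geometric series gives $|\nabla\zeta_l|\lesssim r_l^{-1}$ and $|\nabla^2\zeta_l|\lesssim r_l^{-2}$.

With $h:=j-U$ we have $\dv h=\tilde f$ and $|h|\lesssim\Lambda w$.
Moreover,
\begin{equation}\label{eq:split}
\int_A\tilde f=\sum_{l\le n}\int_A\big(\zeta_l\tilde f+\nabla\zeta_l\cdot h\big)+\int_A\dv\big((1-\Theta_n)h\big).
\end{equation}
Mollify the field in the last integral, apply the Gauss--Green formula, and use the continuity of $(1-\Theta_n)w$.
This bounds the integral in modulus by a constant times $\Lambda\int_{\partial^*A}(1-\Theta_n)w\,d\Hd$, which tends to zero as the balls are exhausted.

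\emph{Local terms.}
Fix $l$ and drop the index.
By Theorem \ref{thm:pw},
\[
\int|\zeta\tilde f|\lesssim\delta\int_{10B}g\lesssim\delta Wr^{d-1}.
\]
Let $\Phi:=\mathbf1_A\nabla\zeta$, and let $\Phi_s$ be its mollification at the scale $s:=\sqrt\eps\,r$.
Then $|\Phi_s|\lesssim r^{-1}$ and $|\nabla\Phi_s|\lesssim(rs)^{-1}$.
Lemma \ref{lem:cons} and an integration by parts give
\[
\Big|\int\Phi_s\cdot h\Big|\lesssim\sqrt\eps\,Wr^{d-1}.
\]
By the upper bound in Lemma \ref{lem:dens} and by \eqref{eq:w}, the total variation of $w\Phi$ is $\lesssim Wr^{d-2}$.
For $|z|\le s$ it follows that
\[
\int w\,|\Phi(\cdot+z)-\Phi|\le\int|(w\Phi)(\cdot+z)-w\Phi|+\int|w(\cdot+z)-w|\,|\Phi(\cdot+z)|\lesssim sWr^{d-2}.
\]
Hence $|\int(\Phi-\Phi_s)\cdot h|\lesssim\Lambda\sqrt\eps\,Wr^{d-1}$.
Since $\Lambda\sqrt\eps\le\delta$, the $l$-th summand in \eqref{eq:split} has modulus $\lesssim\delta W_lr_l^{d-1}$.

\emph{Summation.}
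The balls $B_l$ are disjoint, so the lower bound in Lemma \ref{lem:dens} gives
\[
\Big|\int_A\tilde f\Big|\lesssim\delta\sum_lW_lr_l^{d-1}\lesssim\frac\delta\eta\,P_w(A).
\]
For small $\eps$ this contradicts $F(A)>0$.
\end{proof}

\section{Iterative correction}

The reconstruction replaces an admissible pair by a smaller admissible pair.
Repeating it gives our main result.

\begin{theorem}[Max-flow min-cut theorem with Sobolev flows]\label{thm:main}
Let $d\ge2$ and $X=L^{p,q}(\R^d)$ with $1<p<\infty$ and $1\le q\le\infty$.
For every admissible pair $(f,w)$ there is $u\in W^{1,1}_\loc(\R^d;\R^d)$ such that
\[
\dv u=f,\qquad|u|\le Cw\ \text{ a.e.},\qquad\|\nabla u\|_X\le C\big(\|f\|_X+\|\nabla w\|_X\big).
\]
The constant $C$ depends only on $d,p,q$.
\end{theorem}
\begin{proof}
First let $w$ be smooth and positive.
By Lemma \ref{lem:weight} and Theorems \ref{thm:pw} and \ref{thm:cut}, we can fix $\eps=\eps(d,p,q)$ such that $(\tilde f,w/2)$ is admissible and
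\[
\|\tilde f\|_X\le\tfrac14\big(\|f\|_X+\|\nabla w\|_X\big).
\]
Set $f^{(0)}:=f$.
Given the admissible pair $(f^{(n)},2^{-n}w)$, choose a flux by Lemma \ref{lem:flux}.
Let $U^{(n)}$ be its reconstruction, with $U^{(n)}:=0$ if $f^{(n)}=0$, and put $f^{(n+1)}:=f^{(n)}-\dv U^{(n)}$.
The numbers $\mathcal E_n:=\|f^{(n)}\|_X+2^{-n}\|\nabla w\|_X$ satisfy $\mathcal E_{n+1}\le\frac34\mathcal E_n$.
As $\eps$ is now fixed, $|U^{(n)}|\lesssim2^{-n}w$ and $\|\nabla U^{(n)}\|_X\lesssim\mathcal E_n$.
So $u:=\sum_nU^{(n)}$ has the required properties.

For general $w$, take a flux $j$.
Then $j*\rho_m$ is a flux for $(f*\rho_m,\,w*\rho_m+2^m)$, and this capacity is smooth and positive.
As $m\to-\infty$, the corresponding solutions are bounded in $W^{1,\sigma}_\loc$.
A subsequence converges weakly there and almost everywhere.
The equation and the pointwise bound pass to the limit.
So does the gradient bound, since the norm of $X$ is lower semicontinuous under weak convergence in $L^1_\loc$.
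\end{proof}

\begin{remark}[Necessity of the assumptions]
By the divergence theorem, any Sobolev solution with $|u|\le Cw$ forces \eqref{eq:cut} with the factor $C$.
The theorem fails for $X=L^1$ and $X=L^\infty$.
Indeed, with a large constant $w$ it would give every $f\in C_c^\infty$ a solution with $\|\nabla u\|_X\lesssim\|f\|_X$, which is impossible \cite[Section 2]{BB03}.
\end{remark}

\section{Applications}

\textbf{Bounded solutions.}
Let $[f]:=\sup_A|\int_Af|/\Hd(\partial A)$, where $A$ runs over the bounded smooth open sets.
By Lemma \ref{lem:flux}, this is the least $L^\infty$ norm of a solution of \eqref{eq:div}.
The constant capacity $w=[f]$ in Theorem \ref{thm:main} gives the following answer to the question raised in the introduction.

\begin{corollary}[Bourgain--Brezis theorem for all exponents]
A function $f\in X$ is the divergence of a bounded field with gradient in $X$ if and only if it is the divergence of a bounded field.
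In that case one solution satisfies both $\|u\|_\infty\lesssim[f]$ and $\|\nabla u\|_X\lesssim\|f\|_X$.
\end{corollary}

The isoperimetric inequality gives $[f]\lesssim\|f\|_{L^{d,\infty}}$.
So the Bourgain--Brezis theorem holds in every space $L^{d,q}$.
In particular, each $f\in L^{d,\infty}$ has a bounded solution with $\nabla u\in L^{d,\infty}$.

\textbf{Pointwise bounds.}
The Newtonian solution of \eqref{eq:div} is dominated by the Riesz potential of $|f|$.
Without loss of regularity, this potential can be replaced by the smaller fractional maximal function $M_1f(x):=\sup_{r>0}r\fint_{B(x,r)}|f|$.

\begin{corollary}[Domination by the fractional maximal function]
If $1<p\le d$ and $f\in X$, then \eqref{eq:div} has a solution with $|u|\lesssim M_1f$ almost everywhere and $\|\nabla u\|_X\lesssim\|f\|_X$.
\end{corollary}
\begin{proof}
Let $w:=\sup_i2^i(|f|*\rho_i)\approx M_1f$, and let $M$ be the Hardy--Littlewood maximal operator.
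Since $p\le d$, we have $w\lesssim Mf+\|f\|_X$, which is locally integrable.
Each function in the supremum has gradient $\lesssim Mf$.
Passing to the limit from finite maxima gives $|\nabla w|\lesssim Mf$, as in \cite{KS}.
Hence $\|\nabla w\|_X\lesssim\|f\|_X$.

We check \eqref{eq:cut} by the boxing argument (cf.\ \cite{MZ}).
Every point of $A$ is the center of a ball $B$, of radius $r$, with $|A\cap B|=|B|/2$.
The relative isoperimetric inequality gives
\[
\int_{5B}|f|\lesssim r^{d-1}\inf_Bw\lesssim\int_{B\cap\partial A}w\,d\Hd.
\]
By Vitali's lemma, $(f,Cw)$ is admissible for some $C\lesssim1$.
Theorem \ref{thm:main} now applies.
\end{proof}

\textbf{Side conditions.}
Let $\dot W^1X:=\{h\in W^{1,1}_\loc:\nabla h\in X\}$.
We call a linear subspace $Y$ \emph{solid} if $h\in Y$, $k\in\dot W^1X$ and $|k|\le|h|$ imply $k\in Y$.
For $X=L^p$, examples are $W^{1,p}_0(\Omega)$ for any open set $\Omega$, and its intersections with $L^\infty$ or with weighted Lebesgue spaces.

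\begin{corollary}[Range of the divergence on solid spaces]
Let $Y$ be solid.
Then $f\in\dv(Y^d)$ if and only if $(f,w)$ is admissible for some $w\in Y$.
\end{corollary}
\begin{proof}
If $f=\dv u$ with $u\in Y^d$, take $w=|u|$.
The converse follows from Theorem \ref{thm:main}.
\end{proof}

\section{Conclusion}

For the divergence equation, a bound by a Sobolev capacity and the full gain of one derivative can be achieved together whenever each can be achieved alone.
This holds in every dimension and for every exponent $1<p<\infty$.
Critical scaling is thus not needed for the Bourgain--Brezis phenomenon; its role is to make the cut condition automatic.

Our proof does not decide whether the constant in $|u|\le Cw$ can be taken arbitrarily close to one at the cost of a larger gradient.
It also uses the coarea formula, and so does not directly extend to differential forms of other degrees.

\end{document}
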